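\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ri}{\mathrm i}
\newcommand{\re}{\mathrm e}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Critical temperature of the Falicov--Kimball model]{The critical temperature of the Falicov--Kimball model at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the half-filled Falicov--Kimball model on $\Z^d$ with a small coupling $U$. We prove that chessboard order sets in at a temperature asymptotic to $\pi^{-2}U^2|\log U|^2$ if $d=2$, and to $2\rho_dU^2|\log U|$ if $d\ge3$, where $\rho_d$ is the free density of states at the Fermi level.
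\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we locate the crystallization temperature of the Falicov--Kimball model at weak coupling. The model~\cite{FK} describes spinless electrons hopping on $\Z^d$ among static nuclei, with at most one nucleus per site. An electron and a nucleus interact with strength $2U$ when they share a site. At half filling, the electrons induce a force between the nuclei which favours the two chessboard arrangements.

Kennedy and Lieb~\cite{KL} (see also~\cite{BS}) proved that the chessboards are the ground states for all $U\neq0$. They also showed that, for $d\ge2$, the order survives at low temperature and disappears at high temperature. For large $U$, their two thresholds are of the same order $1/U$. For small $U$ they are far apart: order is obtained below a temperature of order $U^{d+2}$, and disorder above a temperature of order $U$, up to a logarithm. Their theorem was extended to nearby chemical potentials in~\cite{LM}, and much is known at strong coupling~\cite{DFF,GM}. We are not aware of any later improvement of the weak-coupling exponents.

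\medskip

The expected answer comes from infinite dimension. There, van Dongen and Vollhardt~\cite{vDV,vD} found a critical temperature of order $U^2|\log U|$. They also found that the order parameter collapses at about half of this temperature, and is very small in the upper half of the ordered phase. Numerical studies can be found in~\cite{CFJ} and, for $d=2$, in~\cite{MC}.

\medskip

Our main result gives the critical temperature to leading order, constant included, in every dimension $d\ge2$. It coincides with the mean-field value. There are two difficulties. The temperature is much smaller than $U$, so the electronic free energy cannot be expanded in $U$ uniformly in the configuration. In addition, the order to be detected is very weak, and its free energy is far smaller than that of the short-range fluctuations.

\medskip

We deal with both through the Lee--Yang property~\cite{LY,LS}. A Lee--Yang theorem for a class of fermionic Hamiltonians containing the present one was recently obtained by Rayudu, Misawa, Zhao and Takahashi~\cite{RMZT}. We need a version for each subset of the Matsubara frequencies, which we prove directly. At high temperature, we keep the zeros away from the origin by adapting the barrier method of Marcus, Spielman and Srivastava~\cite{MSS} to a gap with zeros on both sides. At low temperature, we use coarse-grained contours, as for Kac potentials~\cite{CP}. Their cost comes from the remainder in a concavity inequality for a trace. This way of obtaining coercivity is found in~\cite{KL} and, for the Su--Schrieffer--Heeger chain, in~\cite[Section 4.4]{GKS}.

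\medskip

We do not prove that there is only one transition inside the window $(1\pm o(1))$ around the mean-field temperature, and we do not determine its order.

\section{The Falicov--Kimball model, and main result}

\subsection{The model}

Let $\Lambda=(\Z/L\Z)^d$ with $d\ge2$ and $L$ even. Let $K$ be the adjacency matrix and $\varepsilon_x=(-1)^{x_1+\dots+x_d}$. Functions on $\Lambda$ are identified with multiplication operators. We encode the nuclei by $\sigma\in\{\pm1\}^\Lambda$, the site $x$ being occupied when $\varepsilon_x\sigma_x=1$. The chessboards are $\sigma=\pm\one$. At half filling, the Hamiltonian is
\[
\sum_{x,y}K_{xy}c_x^\dagger c_y+U\sum_x\varepsilon_x\sigma_x\big(c_x^\dagger c_x-\tfrac12\big),\qquad U>0.
\]
For $v\in[-1,1]^\Lambda$ we set $H(v)=K+U\varepsilon v$. At temperature $T=1/\beta$, tracing out the electrons gives the weight $\det 2\cosh(\beta H(\sigma)/2)$. By the product formula for $\cosh$, it equals $2^{|\Lambda|}\exp W_\F(\sigma)$, where $\F=\{\pi T,3\pi T,5\pi T,\dots\}$ and
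\[
w_\omega(v):=\log\det\Big(1+\frac{H(v)^2}{\omega^2}\Big),\qquad W_I:=\sum_{\omega\in I}w_\omega\quad(I\subset\F).
\]
An interval used as a set of frequencies stands for its intersection with $\F$. We set
\[
Z_I(\varphi):=\sum_\sigma\re^{W_I(\sigma)+\varphi\cdot\sigma},
\]
and we write $\mu_{I,h}$ for the corresponding probability measure when $\varphi=h\one$. The Gibbs measure of the nuclei is $\mu:=\mu_{\F,0}$. Since $\varepsilon H(v)\varepsilon=-H(-v)$, each $w_\omega$ is even.

Deleting a bond changes $W_\F$ by at most $C\beta$, so $\mathsf p(h):=\lim_L|\Lambda|^{-1}\log Z_\F(h\one)$ exists. The chessboard order parameter is the right derivative $m^*(U,T):=\mathsf p'(0^+)$.

\subsection{The mean-field temperature, and main result}

Let $e(k)=2\sum_j\cos k_j$, and let $\langle\cdot\rangle$ be the average over the momenta $k$ of $\Lambda$. We define
\[
\rho(y):=\frac1\pi\lim_{L\to\infty}\Big\langle\frac y{e^2+y^2}\Big\rangle=\frac1\pi\int_0^\infty\re^{-yt}J_0(2t)^d\,dt,
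\]
where $J_n$ is the Bessel function. As $y\to0$, $\rho(y)$ tends to some $\rho_d>0$ if $d\ge3$, and $\rho(y)\sim|\log y|/(2\pi^2)$ if $d=2$. For $y\ge1$, it is of order $1/y$. We set
\[
\boxed{T_0(U):=\begin{cases}\pi^{-2}\,U^2|\log U|^2&\text{if }d=2,\\ 2\rho_d\,U^2|\log U|&\text{if }d\ge3.\end{cases}}
\]

\begin{theorem}\label{th:main}
Let $d\ge2$ and $0<\delta<1$. There is $U_0>0$ such that the following holds for $0<U<U_0$.
\begin{enumerate}
\item If $T\ge(1+\delta)T_0(U)$, then $\mathsf p$ is analytic at $0$ and $m^*(U,T)=0$. Moreover, $\sum_y\E_\mu(\sigma_x\sigma_y)\le6/\delta$ for all large $L$.
\item If $0<T\le(1-\delta)T_0(U)$, then $m^*(U,T)\ge U/4$.
\end{enumerate}
\end{theorem}

To see where $T_0$ comes from, set $\lambda:=\beta U^2$ and
\[
a_\omega(\Delta):=2U^2\Big\langle\frac1{e^2+\omega^2+\Delta^2}\Big\rangle,\qquad A_I(\Delta):=\sum_{\omega\in I}a_\omega(\Delta).
\]
For a constant profile $m$, we have $\partial_mW_I(m)=|\Lambda|\,mA_I(Um)$. Hence the mean-field criterion for order is $A_\F(0)>1$. Comparing the sum with an integral gives, for large $L$,
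\begin{equation}\label{eq:riemann}
\Big|A_{[y,y']}(0)-\lambda\int_y^{y'}\frac{\rho(t)}t\,dt\Big|\le C\lambda\rho(y),\qquad \pi T\le y<y'\le\infty,\quad y\le1.
\end{equation}
So $A_\F(0)\to T_0/T$ as $U\to0$ with $T/T_0$ fixed. Also, $A_\F(0)=\lambda\langle\tanh(\beta e/2)/(2e)\rangle$ increases with $\beta$.

\subsection{Strategy of the proof}

We reduce Theorem~\ref{th:main} to four lemmas, which are proved in Section~\ref{sec:proofs}.

Throughout, $\eta>0$ is small depending on $d$ and $\delta$. Then $U$ is small depending on $\eta$, and $o(1)$ refers to $U\to0$. Finally, $L$ is large depending on $U$ and $T$, so that momentum averages obey the same estimates as the corresponding integrals. The constants $c,C>0$ depend only on $d$ and $\delta$. We write $X\lesssim Y$ for $X\le C|\log U|^CY$.

\subsubsection*{High temperature}
Let $T\ge(1+\delta)T_0$. Then $A_\F(0)\le1-\delta/3$ and $\lambda\rho(U^2)=o(1)$. We say that a finite set $I\subset\F$ is \emph{$(b,\kappa)$-regular} if $F_I(\theta):=Z_I(\ri\theta)$ is positive on $[-\kappa b,\kappa b]^\Lambda$, and if $u_x:=-\partial_xF_I/F_I$ satisfies $u_x(\kappa b\one)\le b$ for all $x$. By (S2) and (S3) below, this implies
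\begin{equation}\label{eq:regular}
0\le u_x(\theta\one)\le\theta/\kappa\qquad\text{for }0\le\theta\le\kappa b.
\end{equation}
In particular, regularity persists when $b$ or $\kappa$ is decreased. We set $b_0=\eta(1-\eta)$.

\begin{lemma}\label{lem:UV}
For every $N<\infty$, the set $I=(U,N]$ is $(b_0,1-A_I(0)-C\eta)$-regular.
\end{lemma}

\begin{lemma}\label{lem:IR}
Let $\Omega\le U$, $b=b_0\Omega/U$ and $\delta/6\le\kappa\le1$. If $(\Omega,N]$ is $(b,\kappa)$-regular, then $(\Omega/2,N]$ is $\big(b/2,\ \kappa-(1+C\eta)A_{(\Omega/2,\Omega]}(0)\big)$-regular.
\end{lemma}

We apply Lemma~\ref{lem:UV}, and then Lemma~\ref{lem:IR} until $\Omega<\pi T$. At each step, $\kappa\ge1-(1+C\eta)A_\F(0)-C\eta\ge\delta/6$. So $(0,N]$ is $(b,\delta/6)$-regular, with $b$ independent of $L$ and $N$. Differentiating~\eqref{eq:regular} at $\theta=0$ bounds the susceptibility by $6/\delta$. All zeros of $h\mapsto Z_{(0,N]}(h\one)$ are purely imaginary (Section~\ref{ssec:stable}), so there are none in the disc $|h|<\delta b/6$. We let $N\to\infty$ and then $L\to\infty$, using the theorems of Hurwitz and Vitali. The even function $\mathsf p$ is analytic in this disc, which proves (1).

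\subsubsection*{Low temperature}
Let $T\le(1-\delta)T_0$, so that $\lambda\gtrsim1$. We keep the high frequencies exactly, and replace the low ones by a self-consistent field.

\begin{lemma}\label{lem:gap}
There are $\Omega,h>0$ such that the magnetization $m=\E_\nu\sigma_x$ of $\nu:=\mu_{(\Omega,\infty),h}$ satisfies, with $\Delta:=Um$,
\[
h=mA_{(0,\Omega]}(\Delta)\qquad\text{and}\qquad\Delta\le\Omega\le U^\eta m^2 .
\]
\end{lemma}

In particular $m\ge U^{1-\eta}$. From now on $L$ is a multiple of $\lfloor U^{-3}\rfloor!$. We cut $\Lambda$ into cubic \emph{blocks} of a side $\ell\le U^{-3}$ chosen later. Two blocks are adjacent if they touch, possibly at a corner. For a set of blocks $\gamma$, we write $|\gamma|$ for the number of its blocks, and $\partial\gamma$ for the blocks outside $\gamma$ which are adjacent to it.

\begin{lemma}\label{lem:contour}
For a suitable $\ell$, one can declare each block $B$, depending on $\sigma$, to be either bad, or good with a sign $s_B=\pm1$, so that the following holds.
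\begin{enumerate}
\item Adjacent good blocks have the same sign. The average of $\sigma$ over a good block is within $m/4$ of $s_Bm$.
\item Let $\gamma$ be a nonempty set of blocks, and let $s$ be a sign function which is constant on each component of its complement. Let $\mathcal A(\gamma,s)$ be the event that all blocks of $\gamma$ are bad, and all blocks of $\partial\gamma$ are good with sign $s$. Then $\mu(\mathcal A(\gamma,s))\le\re^{-|\gamma|/U}$.
\end{enumerate}
\end{lemma}

Let us deduce (2). Call a component of the bad set \emph{small} if its diameter is at most $L/4\ell$ blocks, and \emph{large} otherwise. A small component $\gamma$ can be viewed in $\Z^d$. The part of $\partial\gamma$ lying in any given component of the complement is connected~\cite{Tim}, and it consists of good blocks. Hence some $\mathcal A(\gamma,s)$ occurs.

The same is true for the union $\gamma$ of all large components. Indeed, take two blocks of $\partial\gamma$ joined by a path avoiding $\gamma$. They lie in the exterior of every small component. The path can therefore be rerouted along exterior boundaries into a path of good blocks, so the two signs agree.

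There are at most $C^k$ choices of $(\gamma,s)$ with $|\gamma|=k$ and $\gamma$ a small component containing or surrounding a given block. The same count holds for unions of large components, as these have at most $4k\ell/L$ components. So, with probability at least $1-C\re^{-1/U}$, two given blocks are joined by a path of good blocks. This gives $\E_\mu\bar\sigma^2\ge m^2/4\ge U^2/4$, where $\bar\sigma=|\Lambda|^{-1}\sum_x\sigma_x$. By symmetry, $\mu(\bar\sigma\ge U/4)\ge U^2/16$. Hence $\mathsf p(h')-\mathsf p(0)\ge h'U/4$ for all $h'>0$, and Theorem~\ref{th:main} follows.

\section{Lee--Yang property and expansion of the weight}

\subsection{Stable functions}\label{ssec:stable}

We consider functions $p(\theta,\tau)=\sum_\sigma\re^{\ri\theta\cdot\sigma}p_\sigma(\tau)$, with $p_\sigma$ polynomials, which are real at real points. Such a function is \emph{stable} if it does not vanish when all variables have positive imaginary part. By Hurwitz's theorem, giving a real value to a variable yields a stable function or zero. For each variable $j$, we set $u_j=-\partial_jp/p$ and we write $\mathbf e_j$ for the coordinate vector. A stable $p$ has the following standard properties.

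\begin{itemize}
\item[(S1)] $\Im u_j\ge0$ on the product of upper half-planes. For a variable $\tau_j$, factor $p$. For an angle, write $p=A\re^{\ri\theta}+B\re^{-\ri\theta}$ and note that $|A|\le|B|$. By the open mapping theorem, $\xi p+\partial_jp$ is then stable or zero for all $\xi\in\R$.
\item[(S2)] At real points where $p\ne0$, $u_j$ is nondecreasing in every variable. Hence $\partial_jp\,\partial_kp-p\,\partial_j\partial_kp\ge0$ at all real points.
\item[(S3)] If $p\ne0$ on the real segment $z+[-r,r]\one$, then $t^{-1}\big(u_j(z+t\one)-u_j(z-t\one)\big)$ is nondecreasing on $(0,r]$. This follows from the Nevanlinna representation of $t\mapsto u_j(z+t\one)$.
\item[(S4)] If $p$ is affine in $\tau_j$, then $p-\partial_{\theta_x}\partial_{\tau_j}p$ is stable (compare~\cite{LS}). Indeed, if $p_1=\partial_{\tau_j}p$ is not zero, then $\Im(p/p_1)>0$ and $\Im(-\partial_{\theta_x}p_1/p_1)\ge0$.
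\end{itemize}

The operation in (S4), followed by $\tau_j=0$, replaces $\tau_j$ by $-\ri\sigma_x$ in $p_\sigma$. We call it \emph{gluing} $\tau_j$ to $x$.

For $f=(\omega,\pm)$, let $D_f=\pm\varepsilon(\omega-\ri K)$. This matrix is Hermitian, and $D_f^2=K^2+\omega^2$. Since $\varepsilon(H(\sigma)+\ri\omega)=U\sigma+\ri D_{(\omega,+)}$ and $|\Lambda|$ is even,
\[
\det(\omega^2+H(\sigma)^2)=\det(D_{(\omega,+)}+\ri U\sigma)\det(D_{(\omega,-)}+\ri U\sigma).
\]
For finite $I$, the function $\prod_x\cos\theta_x\prod_{f}\det(D_f-U\tau_{\cdot,f})$ is stable, where $f$ runs over $I\times\{\pm\}$. Gluing each $\tau_{x,f}$ to $x$ gives a positive multiple of $F_I$. So $F_I$ is stable. As it is even, $Z_I(\varphi)\ne0$ when all $\Re\varphi_x>0$.

\subsection{Consequences for real fields}

The use of the Schwarz lemma in the next proof is as in~\cite{AASV}.

\begin{lemma}\label{lem:LY}
Let $I\subset\F$ and $h>0$, and let $m$ be the magnetization of $\mu_{I,h}$. Then $m\ge\tanh h$, and the covariance matrix of $\sigma$ is at most $m/h$. In particular, $m/h$ is nonincreasing in $h$. Moreover,
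\begin{equation}\label{eq:tangentZ}
\log\frac{Z_I(\varphi)}{Z_I(h\one)}\le\frac m{2h}\sum_x(\varphi_x^2-h^2)\qquad\text{for all }\varphi\in\R^\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $I$ is finite. By (S1), $m_x(\varphi):=\partial_x\log Z_I$ has nonnegative real part when all $\Re\varphi_y>0$. Letting $\varphi_x\to0$ shows that the field exerted on $x$ by the other spins is nonnegative, so $m\ge\tanh h$.

Fix $\varphi\in(0,\infty)^\Lambda$. We apply the Schwarz lemma to $m_x$ along the discs $z\mapsto\big(\varphi_y(\frac{1+z}{1-z})^{\pm1}\big)_y$, with all choices of signs. This gives $\sum_y|\partial_ym_x|\varphi_y\le m_x$. By Schur's test, the covariance matrix is at most $\operatorname{diag}(m_x/\varphi_x)$. This says exactly that $\log Z_I$ is concave in the variables $\varphi_x^2$, and~\eqref{eq:tangentZ} follows for $\varphi\ge0$.

Finally, (S1) shows by induction that all derivatives of $Z_I$ are nonnegative on $(0,\infty)^\Lambda$. So its Taylor coefficients at $0$ are nonnegative, and $Z_I(\varphi)\le Z_I(|\varphi|)$.
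\end{proof}

\subsection{Expansion around a constant profile}\label{ssec:expansion}

Fix $m\in[U,1]$ and $\Delta=Um$. For a frequency $\omega$, we set
\[
M=K^2+\omega^2+\Delta^2,\qquad S=\varepsilon(K+\ri\omega)M^{-1/2},\qquad V(v)=UM^{-1/4}vM^{-1/4},\qquad Y(v)=S+V(v).
\]
The matrix $M$ commutes with $\varepsilon$. The matrix $S$ is anti-Hermitian with $\|S\|\le1$, and $Y(m)$ is unitary. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, we introduce the quadratic form
\[
q_\omega(v):=\|V(v)\|_2^2=U^2\sum_{x,y}(M^{-1/2})_{xy}^2v_xv_y .
\]
Its entries are nonnegative, and its row sums equal $a_\omega(\Delta)/2$. So its norm and its diagonal entries satisfy
\begin{equation}\label{eq:q}
\|q_\omega\|=\frac{a_\omega(\Delta)}2\lesssim\frac{U^2}{(\omega+\Delta)(1+\omega)},\qquad (q_\omega)_{xx}=U^2\langle M^{-1/2}\rangle^2\lesssim\frac{U^2}{(1+\omega)^2}.
\end{equation}

\begin{lemma}\label{lem:expansion}
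We have $w_\omega(v)-w_\omega(m)=q_\omega(v)-q_\omega(m)-R_\omega(v)$, where $R_\omega(v)^{1/2}$ is at least the Hilbert--Schmidt distance from $Y(v)$ to the unitary group. Moreover,
\begin{equation}\label{eq:expansion}
\Big|w_\omega(v)-w_\omega(m)-ma_\omega(\Delta)\sum_x(v_x-m)\Big|\le C\log\big(2+\tfrac1\omega\big)\,q_\omega(v-m).
\end{equation}
\end{lemma}

\begin{proof}
We have $Y(v)=M^{-1/4}\varepsilon(H(v)+\ri\omega)M^{-1/4}$. So $w_\omega(v)-w_\omega(m)=\log\det Y^*Y$, and the singular values $y_j$ of $Y=Y(v)$ are at least $c\omega/(1+\omega)$. Also, $\Tr(Y^*Y-1)=q_\omega(v)-q_\omega(m)$. The identity thus holds with $R_\omega=\sum_j(y_j^2-1-2\log y_j)$. This lies between $\sum_j(y_j-1)^2$ and $C\log(2+1/\omega)\sum_j(y_j-1)^2$. The last sum is the squared distance to the unitary group, hence at most $\|Y(v)-Y(m)\|_2^2=q_\omega(v-m)$. Expanding $q_\omega$ around $m$ gives~\eqref{eq:expansion}.
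\end{proof}

We will often use that $\sum_{\omega\le\Omega}\log(2+1/\omega)\lesssim\beta\Omega$ for $U^3\le\Omega\le1$.

\section{Proofs of the lemmas}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:UV}}

We start with estimates on $G^f(\tau):=U(D_f-U\tau)^{-1}$. For $0\le Ut\le\omega/2$, we claim that
\begin{equation}\label{eq:G}
|G^f_{xy}(\pm t\one)|\le g_\omega:=CU\rho(\omega),\qquad\sum_\pm G^{(\omega,\pm)}_{xx}(t\one)\le\frac{t\,a_\omega(0)}{1-U^2t^2/\omega^2}.
\end{equation}
Indeed, $G^f(\pm t\one)=U(D_f\pm Ut)(K^2+y^2)^{-1}$ with $y^2=\omega^2-U^2t^2$. This gives the second bound. It reduces the first one to a bound on the entries of $(K-\ri y)^{-1}$, which is trivial for $y\ge1$. For $y\le1$, on $\Z^d$, these entries are at most $\int_0^\infty\re^{-ys}\prod_j|J_{x_j}(2s)|\,ds$. We have $|J_n(s)|\le\min(1,|s^2-(n^2-\frac14)_+|^{-1/4})$ by~\cite{Kra}, so $|J_n(s)|\le\min(1,|s-s_n|^{-1/2})$ for some $s_n\ge0$. By H\"older's inequality, the integral is at most $C\rho(y)$. The bound carries over to large tori by periodization.

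For an index set $E$, let $\mathcal P(E)\subset\R^E$ be the union over $j,j'\in E$ of the boxes
\[
-t\one-R\mathbf e_j\le\tau\le t\one+R\mathbf e_{j'} .
\]
We call $t\one+R\mathbf e_{j'}$ an \emph{upper corner}. Assume $Rg_\omega\le1/2$. By the formula for rank-one perturbations, $D_f-U\tau$ is invertible along the segments joining $\pm t\one$ to the corners, and
\begin{equation}\label{eq:corner}
|G^f_{xx}(\pm t\one\pm R\mathbf e_y)-G^f_{xx}(\pm t\one)|\le2Rg_\omega^2 .
\end{equation}
Since its eigenvalues are monotone in $\tau$, it is invertible on all of $\mathcal P(\Lambda)$.

Now let $I=(U,N]$, $t=\eta$ and $R=2/\eta^2$. We set
\[
\Theta:=\frac{tA_I(0)}{1-\eta^2}+4R\sum_{\omega\in I}g_\omega^2,\qquad\theta_0:=\arctan b_0-\Theta .
\]
As $\sum g_\omega^2\le C\lambda=o(1)$, we have $\theta_0/b_0\ge1-A_I(0)-C\eta>0$. For $X\subset\Lambda$, define
\[
p_X(\theta,\tau)=\sum_{\sigma\in\{\pm1\}^X}\re^{\ri\theta\cdot\sigma}\prod_f\det\big(D_f-U(\tau-\ri\sigma)\big),
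\]
where $\theta$ and $\sigma$ live on $X$, and $\tau$ lives on $\Lambda\setminus X$. It is stable by (S4), after identifying the unglued variables at each site. We prove by induction on $X$ that
\[
p_X>0\quad\text{and}\quad|u_{\tau_y}|\le\Theta\quad(y\notin X)\qquad\text{on }[-\theta_0,\theta_0]^X\times\mathcal P(\Lambda\setminus X).
\]
For $X=\emptyset$, this follows from~\eqref{eq:G}, \eqref{eq:corner} and (S2). We only write the upper bounds, since the lower ones are symmetric.

Let $x\notin X$, and take a point of the domain associated with $X\cup\{x\}$. Let $z$ be the point obtained by dropping $\theta_x$ and setting $\tau_x=0$. The polynomial $P(\zeta)=p_X(z+\zeta\mathbf e_x)$ has real roots $r_j$. With $\phi=\sum_j\arctan(1/r_j)$, we have
\[
p_{X\cup\{x\}}=2\Re\big[\re^{\ri\theta_x}P(-\ri)\big]=2|P(\ri)|\cos(\theta_x+\phi).
\]
The angle $\phi$ is nondecreasing in $z$, because $\partial_l\phi=\Im u_l(z+\ri\mathbf e_x)\ge0$. It is therefore enough to bound it when $\tau$ is an upper corner. There, $P\neq0$ on $[-R,t]$, and $\arctan(1/r)\le1/(r-t)$ for $r$ outside this interval. Hence $\phi\le u_{\tau_x}(z+t\mathbf e_x)\le\Theta$. It follows that $p_{X\cup\{x\}}>0$, and that its function $u_{\theta_x}=\tan(\theta_x+\phi)$ is at most $b_0$.

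Next, let $y\notin X\cup\{x\}$, with $\tau$ still an upper corner. By (S1),
\[
u(\zeta):=u_{\tau_y}(z+\zeta\mathbf e_x)=c_0+c'\zeta+\sum_j\frac{c_j}{r_j-\zeta},\qquad c',c_j\ge0 .
\]
The corresponding function for $p_{X\cup\{x\}}$ equals
\[
\Re u(\ri)+\tan(\theta_x+\phi)\Im u(\ri)\le c_0+c'b_0+\sum_jc_j\frac{r_j+b_0}{r_j^2+1}\le u(t)\le\Theta .
\]
Here we used $\frac{r+b_0}{r^2+1}\le\frac1{r-t}$. This is clear for $r>t$, and it holds for $r<-R$ because $R(t-b_0)=2\ge1+b_0t$. By (S2), the induction is complete.

Finally, $p_\Lambda$ is a positive multiple of $F_I$, and any site $x$ can be added last. So $I$ is $(b_0,\theta_0/b_0)$-regular. \qed

\subsection{Proof of Lemma~\ref{lem:IR}}

We first describe the effect of a single gluing.

\begin{lemma}\label{lem:glue}
Let $p$ be stable and affine in $\tau_j$, and let $p'$ be obtained by gluing $\tau_j$ to $x$. At a real point $z$ with $\tau_j=0$ and $p(z)\ne0$, set
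\[
m=u_{\theta_x}(z),\qquad G=u_{\tau_j}(z),\qquad k=\partial_{\tau_j}u_{\theta_x}(z)\ge0 .
\]
Then $p'(z)=(1-mG+k)p(z)$. Let $y\ne0$, $s=G+k/y$ and $t=m+y$, and assume that $|mG|<1$ and $|st|<1$. If $y>0$, then for each variable $l\ne j$,
\[
u'_l(z)\le u_l\big(z+(\arctan s)\mathbf e_{\theta_x}+t\mathbf e_j\big).
\]
If $y<0$, the reverse inequality holds.
\end{lemma}

\begin{proof}
Let $n=(u_l-u_l(z))p$. We shift $\theta_x$ by $\arctan s'$, set $\tau_j=t'$, and divide by $p(z)\cos\arctan s'$. Then $p$ and $n$ become
\[
\hat p=1-ms'-Gt'+(mG-k)s't',\qquad\hat n=n_1s'+n_2t'-n_3s't',
\]
with $n_1,n_2\ge0$. Gluing gives the formula for $p'(z)$, as well as $u_l'(z)-u_l(z)=n_3/(1-mG+k)$.

By (S1), $\xi p-n$ is stable or zero for every real $\xi$. Then (S2) at $z$ reads
\[
k\xi^2+(Gn_1+mn_2-n_3)\xi+n_1n_2\ge0 .
\]
Therefore $|n_3-Gn_1-mn_2|\le2\sqrt{kn_1n_2}\le kn_1/|y|+|y|n_2$. For $y>0$ we get $n_3\le n_1s+n_2t$, that is, $\hat n(s,t)\ge n_3(1-st)$. For $y<0$ we get the opposite inequality. Since $\hat p(s,t)=(1-mG+k)(1-st)>0$, the result follows.
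\end{proof}

We turn to Lemma~\ref{lem:IR}. Let $I=(\Omega/2,\Omega]$, which we may assume nonempty, and let $F=F_{(\Omega,N]}$, with logarithmic derivatives $u^F_x$. We set
\[
b'=\tfrac34b,\qquad t=(1+\eta)b',\qquad g=\max_{\omega\in I}g_\omega,\qquad R=\frac1{2g},\qquad n=2|I| .
\]
Then $Ut\le2\eta\omega$ on $I$. Since $A_I(0)\le C\lambda\rho(\Omega)=o(1)$, we have
\begin{equation}\label{eq:gn}
gn\le CA_I(0)\,\Omega/U\le CA_I(0)\,b/\eta=o(b).
\end{equation}
For $\theta\in[-\kappa b',\kappa b']^\Lambda$, properties (S2) and (S3) give
\begin{equation}\label{eq:lip}
|u_x^F(\theta)|\le b',\qquad u^F_x(\theta+y\one)-u^F_x(\theta-y\one)\le8y/\kappa\quad\text{for }0\le y\le\kappa b/4 .
\end{equation}

We start from $F(\theta)\prod_f\det(D_f-U\tau_{\cdot,f})$, with $f\in I\times\{\pm\}$, and glue the variables $j=(x,f)$ one at a time. Let $X$ be the set of glued variables, and $n_x\le n$ the number of them at the site $x$. We write $\mathbf n=(n_x)_x$. We claim that $p_X>0$ on the domain
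\[
|\theta_x|\le\kappa b'-3gn_x,\qquad\tau\in\mathcal P(X^c),
\]
and that the following bounds hold there, for some $g'=o(g)$ independent of $X$.
\begin{enumerate}
\item[(a)] $u^F_x(\theta-3g\mathbf n)\le u_{\theta_x}\le u^F_x(\theta+3g\mathbf n)$, and $|u_{\tau_j}|\le2g$ for $j\notin X$.
\item[(b)] At $\tau=t\one$, we have $u_{\tau_{x,f}}\le G^f_{xx}(t\one)$ and $u_{\theta_x}\le u^F_x(\theta+\mathbf s)$, where $s_x=\sum_{f:(x,f)\in X}\big(G^f_{xx}(t\one)+g'\big)$.
\end{enumerate}
For $X=\emptyset$, this follows from~\eqref{eq:G} and~\eqref{eq:corner}.

Let us glue $j=(x,f)\notin X$, with the notation of Lemma~\ref{lem:glue}. Positivity is preserved, since $|mG|\le2gb'<1$. By (S2), it suffices to prove the upper bounds at points $z$ where $\tau_j=0$ and the remaining $\tau$ is an upper corner or $t\one$. The point $z-R\mathbf e_j$ then belongs to the domain of $p_X$. By (a) and~\eqref{eq:lip},
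\[
\frac{kR}2\le\frac{kR}{1+GR}=u_{\theta_x}(z)-u_{\theta_x}(z-R\mathbf e_j)\le\frac{24gn}\kappa .
\]
We take $y=t-m\ge\eta b'$. Then $k/y\le96g^2n/(\kappa\eta b')=o(g)$ by~\eqref{eq:gn}. So the angle $\arctan(G+k/y)$ has modulus at most $3g$, and it is at most $G+g'$ with $g'=o(g)$. Lemma~\ref{lem:glue} compares $z$ with a point in the domain of $p_X$, and gives the upper bounds in (a) and (b). The lower bounds follow in the same way at the lower corners, with $y=-t-m$.

When all variables are glued, we obtain a positive multiple of $F_{(\Omega/2,N]}$. It is positive on $[-r,r]^\Lambda$, with $r=\kappa b'-3gn=\kappa b'(1-o(1))$. By~\eqref{eq:G} and~\eqref{eq:gn}, we have $0\le s_x\le s:=(1+C\eta)A_I(0)b'$. By (b) and~\eqref{eq:regular}, $u_x(r\one)\le(r+s)/\kappa$. Since $(r+s)/\kappa\ge b/2$ and
\[
\frac{\kappa r}{r+s}\ge\kappa-\frac{\kappa s}r\ge\kappa-(1+C\eta)A_I(0),
\]
Lemma~\ref{lem:IR} follows. \qed

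\subsection{Proof of Lemma~\ref{lem:gap}}

We define
\[
m_1=U^{\eta/2},\qquad m_{k+1}=2(U^{1-\eta}m_k)^{1/2},\qquad\Omega_k=U^\eta m_k^2 .
\]
Then $\Omega_{k+1}=4Um_k$, and $m_k$ decreases to $4U^{1-\eta}$. We fix $N$ with $2^{3-N}\le\eta$. Then $\Omega_N\le U^{2-2\eta}$, and $2m_{k+1}\le m_k$ for $k<N$.

Write $A_k=A_{(0,\Omega_k]}$. We have $\langle1_{\{|e|\le\Delta\}}\rangle\ge c\Delta$, and there are at least $c\beta y$ frequencies below $y\ge U^{2-\eta}$. So, for $U^{2-\eta}\le\Delta\le U$,
\begin{equation}\label{eq:Ak}
A_k(\Delta)\ge c\lambda\min(1,\Omega_k/\Delta),\qquad A_k(\Delta)-A_k(2\Delta)\ge c\lambda\quad\text{if }\Delta\le\Omega_k .
\end{equation}

For $0<m<1$, let $h_k(m)$ be the field for which $\nu_k=\mu_{(\Omega_k,\infty),h_k(m)}$ has magnetization $m$. By Lemma~\ref{lem:LY}, $h_k(m)/m$ is nondecreasing. So
\[
\phi_k(m):=h_k(m)/m-A_k(Um)
\]
is continuous and increasing, and it tends to $+\infty$ as $m\to1$. We look for a zero of $\phi_k$. We have $m\phi_k=\mathcal J_k'$, where
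\[
|\Lambda|\,\mathcal J_k(m):=\min_{\nu'}\big\{-\operatorname{Ent}(\nu')-\E_{\nu'}W_{(\Omega_k,\infty)}\big\}-W_{(0,\Omega_k]}(m).
\]
The minimum is over the probability measures of mean magnetization $m$, and it is attained at $\nu_k$. We use $\nu_k$ as a trial state for $\mathcal J_{k+1}$, and conversely. By~\eqref{eq:q}, \eqref{eq:expansion} and the covariance bound of Lemma~\ref{lem:LY}, we get for $m\ge U$
\begin{equation}\label{eq:J}
\mathcal J_{k+1}(m)-\mathcal J_k(m)\lesssim\frac{\lambda\Omega_km}{h_k(m)},\qquad\mathcal J_k(m)-\mathcal J_{k+1}(m)\lesssim\frac{\lambda\Omega_km}{h_{k+1}(m)} .
\end{equation}

We claim that $\phi_k(m_k)\le0$ for some $k\le N$. Assume not, and let $k<N$. On $[m_k,2m_k]$, both $\phi_k$ and $\phi_{k+1}$ are positive. By~\eqref{eq:Ak}, $h_k(m)$ and $h_{k+1}(m)$ are at least $c\lambda m$ there, so $|\mathcal J_k-\mathcal J_{k+1}|\lesssim U^\eta m_k^2$. Comparing the increments over this interval gives $\phi_{k+1}(m_k)\le\phi_k(2m_k)+o(1)$. With $r_k=h_k(2m_k)/2m_k$, we deduce that
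\begin{align*}
r_{k+1}\le\frac{h_{k+1}(m_k)}{m_k}&\le r_k-A_k(2Um_k)+A_{k+1}(Um_k)+o(1)\\
&\le r_k-A_{(\Omega_{k+1},\Omega_k]}(0)+C\lambda\rho(U^2)+o(1).
\end{align*}
In the last step we used $\Omega_{k+1}=4Um_k$ and $a_\omega(0)-a_\omega(\Delta)\le a_\omega(0)\Delta^2/\omega^2$. Now $r_1\le1+o(1)$ because $m\ge\tanh h$, and $\lambda\rho(U^2)=o(\beta T_0)$. Summing over $k$ and using~\eqref{eq:riemann}, we find
\[
r_N\le1+o(1)-(1-C\eta)\beta T_0<0,
\]
which is absurd.

Let $k$ be the first index with $\phi_k(m_k)\le0$, and let $m\ge m_k$ be the zero of $\phi_k$. It minimizes $\mathcal J_k$, and $\Omega_k\le U^\eta m^2$. It remains to prove that $Um\le\Omega_k$. This is clear if $k=1$. Otherwise, assume that $m>4m_{k-1}$. Since $\phi_{k-1}(m_{k-1})>0$, \eqref{eq:Ak} gives $\phi_{k-1}\ge c\lambda$ on $[m/2,m]$. Also, $h_k(m)/m=A_k(Um)\ge c\lambda m_{k-1}/m$. Using~\eqref{eq:J} and $\mathcal J_k(m)\le\mathcal J_k(m/2)$, we obtain
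\[
c\lambda m^2\le\mathcal J_{k-1}(m)-\mathcal J_{k-1}(m/2)\lesssim\Omega_{k-1}\frac m{m_{k-1}}\le U^\eta m^2 .
\]
This contradicts $\lambda\gtrsim1$. \qed

\subsection{Proof of Lemma~\ref{lem:contour}}

We use Section~\ref{ssec:expansion} with the value of $m$ given by Lemma~\ref{lem:gap}. We write $W_\le=W_{(0,\Omega]}$, $W_>=W_{(\Omega,\infty)}$ and $Z_>=Z_{(\Omega,\infty)}$. We set $\alpha:=h/m=A_{(0,\Omega]}(\Delta)$, so that $c\lambda\le\alpha\lesssim\lambda$. Our scales are
\[
\zeta=U^{\eta/5},\qquad\xi=\lceil1/\Delta\rceil,\qquad\ell=4\xi\lceil\zeta^{-3}\rceil,\qquad\omega_*=\zeta^2\Delta,\qquad\mathcal E=\lambda m^2\xi\ell^{d-1}.
\]
The quantity $\mathcal E$ is the typical cost of an interface crossing a block. Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:scales}
\zeta^{-1}\lambda\ell^{d-1}\le\lambda\Omega\ell^d\le C\zeta^2\mathcal E,\qquad\beta\omega_*\ell^{d-1}\le\zeta^2\mathcal E,\qquad\zeta\mathcal E\gtrsim U^{-1-\eta}.
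\end{equation}

\subsubsection*{Good blocks}
Distances are taken in the supremum norm. For $\omega>\omega_*$, let $n_\omega=\lceil|\log U|^2(1+1/\omega)\rceil\lesssim\zeta\ell$. We define the layers
\[
L_\omega(\gamma,j)=\{x:\ j<\dist(x,\gamma)\le j+2n_\omega\},
\]
and, for each block $B$, the quadratic form
\[
\mathcal N_B(v)=\frac1\ell\sum_{\gamma'}\sum_{j=0}^{\ell/2}\sum_{\omega>\omega_*}q_\omega\big(v1_{B\cap L_\omega(\gamma',j)}\big).
\]
Here $\gamma'$ runs over the nonempty sets of blocks adjacent to $B$. For given $\gamma'$ and $\omega$, a site lies in at most $2n_\omega$ layers. So~\eqref{eq:q} gives
\begin{equation}\label{eq:N}
\|\mathcal N_B\|\lesssim\lambda\xi/\ell,\qquad\Tr\mathcal N_B\lesssim\lambda\ell^{d-1}.
\end{equation}

We cut the blocks into cubic \emph{cells} $b$ of side $\xi$, and write $b\sim b'$ if two cells share a face. Let $v_b$ be the average of $v$ over $b$. Let $P$ be the orthogonal projection onto the functions constant on cells, and $P^\perp=1-P$. With $B^+$ the $\ell/4$-neighbourhood of $B$, we set
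\[
\mathcal B_B(v)=\lambda\xi^d\sum_{b\subset B^+}(|v_b|-m)^2+\lambda\xi^d\sum_{\substack{b\sim b'\\ b,b'\subset B^+}}(v_b-v_{b'})^2+\zeta^{-1}\mathcal N_B(P^\perp v).
\]
The block $B$ is \emph{good} if $\mathcal B_B(\sigma)\le\zeta\mathcal E$.

Assume that $B$ is good. Two neighbouring cells on which $\sigma_b$ has opposite signs contribute at least $c\lambda\xi^dm^2$ to $\mathcal B_B$. So there are at most $C\zeta(\ell/\xi)^{d-1}$ such pairs in $B^+$. By the isoperimetric inequality in a discrete cube, the minority sign occupies a fraction at most $C\zeta^{d/(d-1)}$ of $B^+$. We let $s_B$ be the majority sign. Then
\[
\sum_{x\in B}\big((P\sigma)_x-s_Bm\big)^2\le C\zeta^{1+1/d}m^2\ell^d .
\]
The neighbourhoods of two adjacent blocks share a cube of side $\ell/2$, so part (1) of the lemma follows. With~\eqref{eq:N}, we also get
\begin{equation}\label{eq:good}
\mathcal N_B(s_B\sigma-m)\lesssim\zeta^{1+1/d}\mathcal E .
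\end{equation}

The cost of bad blocks is given by the following result, which we prove in Section~\ref{ssec:coercivity}.

\begin{proposition}\label{prop:coercive}
There are a number $c_U\gtrsim1$ and nonnegative quadratic forms $Q_\pm$ with the following properties. The form $Q=Q_+-Q_-$ satisfies $Q(v)\le\frac\alpha2|v|^2$. The trace of $Q_+$ over any block is $\lesssim\lambda\Omega\ell^d$. For all $v\in[-1,1]^\Lambda$,
\[
W_\le(v)-W_\le(m)\le Q(v)-\frac\alpha2m^2|\Lambda|-c_U\sum_B\mathcal B_B(v).
\]
\end{proposition}

\subsubsection*{Exchanging two configurations}
Fix $\gamma$ and $s$ as in Lemma~\ref{lem:contour}. For an integer $r\in[\ell/4,\ell/2]$, let $\Gamma=\{x:\dist(x,\gamma)\le r\}$. We write $v\oplus\tilde v$ for the profile equal to $v$ on $\Gamma$, and to $s\tilde v$ outside. We also set
\[
\mathcal L_r(u)=\sum_{\omega>\omega_*}\Big[q_\omega\big(u1_{L_\omega(\gamma,r-2n_\omega)}\big)+q_\omega\big(u1_{L_\omega(\gamma,r)}\big)\Big].
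\]

\begin{lemma}\label{lem:swap}
For all $v,\tilde v\in[-1,1]^\Lambda$,
\[
\sum_{\omega\in\F}\big|w_\omega(v)+w_\omega(\tilde v)-w_\omega(\tilde v\oplus v)-w_\omega(v\oplus\tilde v)\big|\lesssim\mathcal L_r(sv-m)+\mathcal L_r(\tilde v-m)+\zeta^2\mathcal E|\gamma| .
\]
Moreover, if $|u_x|\le2$ for all $x$, then $\min_r\mathcal L_r(u)\le C\sum_{B\in\partial\gamma}\mathcal N_B(u)+\zeta^2\mathcal E|\gamma|$.
\end{lemma}

\begin{proof}
Let first $\omega\le\omega_*$. We delete the bonds leaving $\Gamma$, which is a perturbation of rank at most $C\ell^{d-1}|\gamma|$. By interlacing, each $w_\omega$ changes by at most $C\log(2+1/\omega)\ell^{d-1}|\gamma|$. After this deletion the four terms cancel, because a change of sign on a component does not affect the spectrum of $H^2$. By~\eqref{eq:scales}, these frequencies contribute $\lesssim\zeta^2\mathcal E|\gamma|$.

Let now $\omega>\omega_*$. By Bernstein's theorem, $\log(1+y^2/\omega^2)$ is approximated on $[-2d-1,2d+1]$ by an even polynomial of degree at most $n$, with error
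\[
\epsilon(n)=U^{-C}(1+\omega)^{-2}\re^{-cn\min(\omega,1)} .
\]
So the diagonal entry of $\log(1+H^2/\omega^2)$ at $x$ changes by at most $2\epsilon(n)$ between two profiles which agree, up to a global sign, within distance $n$ of $x$.

We write the four-term combination as the sum over $x$ of its diagonal entries $\Phi_x$. Let $\Phi'_x$ be the same quantity with $s$ replaced by $1$, and with $v,\tilde v$ replaced by
\[
m+(sv-m)1_{\mathsf L},\qquad m+(\tilde v-m)1_{\mathsf L},\qquad\text{where }\mathsf L=L_\omega(\gamma,r-2n_\omega)\cup L_\omega(\gamma,r).
\]
If $r-n_\omega<\dist(x,\gamma)\le r+n_\omega$, the ball of radius $n_\omega$ around $x$ lies in $\mathsf L$, and $s$ is constant on it. Then $|\Phi_x-\Phi_x'|\le8\epsilon(n_\omega)$. For any other $x$, the ball of radius $n=\max(n_\omega,|\dist(x,\gamma)-r|-1)$ lies in $\Gamma$ or in its complement. Then $|\Phi_x|$ and $|\Phi'_x|$ are at most $4\epsilon(n)$. Hence
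\[
\sum_x|\Phi_x-\Phi'_x|\le U^{10}(1+\omega)^{-2}|\gamma|,
\]
and the sum of these errors over $\omega$ is at most $\zeta^2\mathcal E|\gamma|$. Finally, we apply~\eqref{eq:expansion} to the four terms of $\sum_x\Phi'_x$. The constant and linear parts cancel, and the first claim follows.

For the second claim, we average over $r$ and split each layer along the blocks of $\partial\gamma$. Pairs of equal or adjacent blocks are bounded by the Cauchy--Schwarz inequality. Polynomial approximation of $M^{-1/2}$ gives $(q_\omega)_{xy}\le U^{-C}(1+\omega)^{-2}\re^{-c\Delta\dist(x,y)}$. Since $\Delta\ell\ge\zeta^{-3}$, the other pairs contribute at most $\zeta^2\mathcal E|\gamma|$.
\end{proof}

\subsubsection*{The contour estimate}
We write $X\approx X'$ if $|X-X'|\lesssim\zeta^{1+1/d}\mathcal E|\gamma|$. By~\eqref{eq:good} and Lemma~\ref{lem:swap}, $\mathcal A(\gamma,s)$ is the union over $r$ of events $\mathcal A_r$ on which $\mathcal L_r(s\sigma-m)\approx0$. We fix $r$.

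Let $\tilde\sigma$ be distributed according to $\nu$. Its mean is $m$, and its covariance is at most $1/\alpha\lesssim1$ by Lemma~\ref{lem:LY}. We use~\eqref{eq:q}, \eqref{eq:scales} and Markov's inequality. There is an event $\mathcal T$ with $\nu(\mathcal T)\ge1/2$ on which
\begin{equation}\label{eq:typical}
\mathcal L_r(\tilde\sigma-m)+\sum_{\omega\le\Omega}\log\big(2+\tfrac1\omega\big)\,q_\omega\big((\tilde\sigma-m)1_\Gamma\big)\lesssim\zeta^2\mathcal E|\gamma| .
\end{equation}

For $\sigma\in\mathcal A_r$ and $\tilde\sigma\in\mathcal T$, we set $\sigma'=\tilde\sigma\oplus\sigma$ and $\sigma''=\sigma\oplus\tilde\sigma$. The map $(\sigma,\tilde\sigma)\mapsto(\sigma',\sigma'')$ is injective. We apply Lemma~\ref{lem:swap} to $(\sigma,\tilde\sigma)$, then to $(\sigma,m)$, and then to $(\sigma',m)$ with $s$ replaced by $1$. This gives
\begin{align*}
W_>(\sigma)+W_>(\tilde\sigma)&\approx W_>(\sigma')+W_>(\sigma''),\\
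W_\le(\sigma)+W_\le(m)&\approx W_\le(m\oplus\sigma)+W_\le(\sigma\oplus m),\\
W_\le(\sigma')+W_\le(m)&\approx W_\le(m\oplus\sigma)+W_\le\big(m+(\tilde\sigma-m)1_\Gamma\big).
\end{align*}
By~\eqref{eq:expansion}, \eqref{eq:typical} and Lemma~\ref{lem:gap}, the last term is $\approx W_\le(m)+h\sum_\Gamma(\tilde\sigma_x-m)$. Combining these relations, we find
\[
\log\frac{\mu(\sigma)\nu(\tilde\sigma)}{\mu(\sigma')}\approx W_>(\sigma'')+h\sum_{x\notin\Gamma}s_x\sigma''_x-\log Z_>(h\one)+hm|\Gamma|+W_\le(\sigma\oplus m)-W_\le(m).
\]
For $B\in\gamma$ we have $B^+\subset\Gamma$, so $\mathcal B_B(\sigma\oplus m)=\mathcal B_B(\sigma)>\zeta\mathcal E$. We insert Proposition~\ref{prop:coercive}, and sum over $\sigma'$ and $\sigma''$. For small $U$, we obtain
\begin{equation}\label{eq:Ar}
\mu(\mathcal A_r)\le2\,\re^{-\frac34c_U\zeta\mathcal E|\gamma|}\,\Pi(\re^f).
\end{equation}
Here $f(u)=Q(u\oplus m)-\frac\alpha2m^2|\Lambda\setminus\Gamma|$ for $u\in\R^\Gamma$, and $\Pi$ is the positive measure on $\{\pm1\}^\Gamma$ given by
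\[
\Pi(G)=\frac{\re^{hm|\Gamma|/2}}{Z_>(h\one)}\sum_{\sigma''}\re^{W_>(\sigma'')+h\sum_{x\notin\Gamma}s_x\sigma''_x}\,G(\sigma''|_\Gamma).
\]

By~\eqref{eq:tangentZ}, $\Pi(\re^{\varphi\cdot u})\le\re^{|\varphi|^2/2\alpha}$ for all $\varphi\in\R^\Gamma$. So, on positive mixtures of exponentials, $\Pi$ is bounded by the centred Gaussian measure of covariance $1/\alpha$.

The function $f$ is a quadratic polynomial with $f(u)\le\frac\alpha2|u|^2$. On $\{\pm1\}^\Gamma$, it coincides with
\[
f_1(u)=f(u)-\tfrac12\alpha U^2(|u|^2-|\Gamma|),
\]
whose Hessian $\mathsf N$ is at most $(1-U^2)\alpha$. Let $u^*$ be the maximizer of $f_1-\frac\alpha2|u|^2$. The maximum is at most $\alpha U^2|\Gamma|/2$. In the Taylor expansion of $f_1$ at $u^*$, we replace $\mathsf N$ by its positive part $\mathsf N_+$. This increases $f_1$, and turns $\re^{f_1}$ into a Gaussian mixture of exponentials. Computing the Gaussian integral, we get
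\[
\log\Pi(\re^f)\le\frac{\alpha U^2|\Gamma|}2-\frac12\log\det\Big(1-\frac{\mathsf N_+}\alpha\Big)\lesssim\alpha U^2|\Gamma|+\frac{\Tr\mathsf N_+}\alpha\lesssim\zeta^2\mathcal E|\gamma| .
\]
In the last step we used $\Tr\mathsf N_+\le2\Tr(Q_+|_\Gamma)\lesssim\lambda\Omega\ell^d|\gamma|$, $U^2\le\Omega$ and~\eqref{eq:scales}. Summing~\eqref{eq:Ar} over $r$ and using~\eqref{eq:scales} again, we conclude that
\[
\mu(\mathcal A(\gamma,s))\le2\ell\,\re^{-\frac12c_U\zeta\mathcal E|\gamma|}\le\re^{-|\gamma|/U}.
\]
This proves Lemma~\ref{lem:contour}. \qed

\subsection{Coercivity at the self-consistent profile}\label{ssec:coercivity}

It remains to prove Proposition~\ref{prop:coercive}. Let $\mathcal D$ be the quadratic form with Fourier symbol $\min(1,\xi^2|p|^2)$, for $p\in[-\pi,\pi]^d$. We first note that
\begin{equation}\label{eq:poincare}
|P^\perp v|^2+\xi^d\sum_{b\sim b'}(v_b-v_{b'})^2\le C\mathcal D(v).
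\end{equation}
Indeed, the left side is at most $C|v|^2$, and at most $C\xi^2|\nabla v|^2$ by Poincar\'e's inequality. One then splits $v$ into the modes $|p|\le1/\xi$ and $|p|>1/\xi$.

In the first two steps, we fix $\omega\le\Delta$. By Lemma~\ref{lem:expansion}, $Y(v)=O+E$ with $O$ unitary and $\|E\|_2^2\le R_\omega(v)$.

\subsubsection*{Step 1. Variations of the profile}
The Hermitian and anti-Hermitian parts of $O$ commute. Hence $[V(v),S]=[\Re O,\ri\Im E]+[\Re E,S]$, and
\begin{equation}\label{eq:comm}
C_\omega(v):=\tfrac1{16}\|[V(v),S]\|_2^2\le\tfrac12R_\omega(v).
\end{equation}
We claim that
\begin{equation}\label{eq:stiff}
\tfrac12a_\omega(\Delta)|v|^2-q_\omega(v)+C_\omega(v)\ge c\,\frac{U^2}\Delta\,\mathcal D(v).
\end{equation}
Let $\chi(k)=(e(k)^2+\omega^2+\Delta^2)^{-1/2}$ and $z(k)=(e(k)+\ri\omega)\chi(k)$, and let a prime denote evaluation at $k+p$. Since $V(v)$ commutes with $\varepsilon$, the symbol of the left side is
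\[
U^2\Big\langle\tfrac12(\chi-\chi')^2+\tfrac1{16}\chi\chi'|z-z'|^2\Big\rangle .
\]
For $|e|\le\Delta$, the integrand is at least $c\Delta^{-2}\min(1,(e'-e)^2/\Delta^2)$. To see this, use the first term if $|e'|\ge2\Delta$, and the real part of $z-z'$ otherwise.

We restrict the average to the set $\mathcal S=\{|e|\le\Delta,\ |\cos k_j|\le1/2\text{ for all }j\}$, which has measure at least $c\Delta$. We write
\[
e'-e=x_0\,e(k)+\sum_jx_j\cos k_j+\sum_jy_j\sin k_j,\qquad\sum_{j=1}^dx_j=0,
\]
where $2x_0+x_j=2(\cos p_j-1)$ and $y_j=-2\sin p_j$. Let $\mathsf n^2=x_0^2\Delta^2+\sum_{j=1}^d(x_j^2+y_j^2)$. Then $\mathsf n\ge c\min(\Delta,|p|)$, and $|e'-e|\le C\mathsf n$ on $\mathcal S$. The set $\mathcal S$ is invariant under permutations and sign changes of the $k_j$. So the three parts of $e'-e$ are orthogonal on $\mathcal S$, and the mean square of $e'-e$ over $\mathcal S$ is at least $c\mathsf n^2$. Hence the mean of $\min(1,(e'-e)^2/\Delta^2)$ over $\mathcal S$ is at least $c\min(1,\mathsf n^2/\Delta^2)$. This proves~\eqref{eq:stiff}.

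\subsubsection*{Step 2. Modulus of the profile}
Let $X_b=\Delta M^{-1/2}1_b$. Then $\sum_bX_bX_b^*\le1$ and $c\xi^d\Delta\le\|X_b\|_2^2\lesssim\xi^d\Delta$. For the constant profile $v_b$, we have $Y(v_b)^*Y(v_b)=1+(U^2v_b^2-\Delta^2)M^{-1}$. Therefore
\[
\|Y(v_b)X_b\|_2^2=\|X_b\|_2^2\Big(1+\vartheta\Big(\frac{v_b^2}{m^2}-1\Big)\Big),\qquad\vartheta=\frac{\Delta^2\langle M^{-2}\rangle}{\langle M^{-1}\rangle}.
\]
We have $\vartheta\le1$ and $\vartheta\gtrsim1$. So $\big(\|Y(v_b)X_b\|_2-\|X_b\|_2\big)^2\gtrsim(U^2/\Delta)\,\xi^d(|v_b|-m)^2$. On the other hand, $Y(v_b)=O+E-V(v-v_b)$ and $\|OX_b\|_2=\|X_b\|_2$. Summing over the cells, we get
\begin{equation}\label{eq:modulus}
\frac{U^2}\Delta\,\xi^d\sum_b(|v_b|-m)^2\lesssim R_\omega(v)+T_\omega(v),\qquad T_\omega(v):=\sum_b\|V(v-v_b)X_b\|_2^2 .
\end{equation}

The diagonal entries of the form $T_\omega$ are at most $2(q_\omega)_{xx}+2\xi^{-2d}(U/\Delta)^2\|X_b\|_2^2\lesssim U^2$. To bound the form itself, let $\psi(x-y)=(M^{-3/4})_{xy}^2$. Since $\|M^{-1/4}\|^2\le1/\Delta$,
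\[
T_\omega(v)\le U^2\Delta\sum_{x,y}\big(v_x-(Pv)_y\big)^2\psi(x-y).
\]
By Parseval's identity, $\sum\psi=\langle M^{-3/2}\rangle\lesssim\Delta^{-2}$ and $\sum|x|^2\psi(x)\le C\langle M^{-5/2}\rangle\lesssim\Delta^{-4}$. We write $v_x-(Pv)_y=(v_x-v_y)+(P^\perp v)_y$ and use~\eqref{eq:poincare}. This gives $T_\omega\lesssim(U^2/\Delta)\,\mathcal D$.

\subsubsection*{Step 3. Conclusion}
There are of order $\beta\Delta$ frequencies $\omega\le\Delta$, and all of them are at most $\Omega$. We set $Q_0=\sum_{\omega\le\Omega}q_\omega$, $R=\sum_{\omega\le\Omega}R_\omega$ and $Q_-=\sum_{\omega\le\Delta}C_\omega$, as well as
\[
Q_1(v)=\sum_{\omega\le\Delta}T_\omega(v)+\lambda\xi^d\sum_{b\sim b'}(v_b-v_{b'})^2+\zeta^{-1}\sum_B\mathcal N_B(P^\perp v).
\]
By~\eqref{eq:modulus}, $\sum_B\mathcal B_B\lesssim R+Q_1$. By Step 2, \eqref{eq:N}, \eqref{eq:poincare} and~\eqref{eq:stiff},
\[
Q_1(v)\lesssim\lambda\mathcal D(v)\le C\Big(\frac\alpha2|v|^2-Q_0(v)+Q_-(v)\Big).
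\]
So there is $c'\le1/2$ with $c'\gtrsim1$ such that $Q_+:=Q_0+c'Q_1$ satisfies $Q_+(v)-Q_-(v)\le\frac\alpha2|v|^2$. The trace of $Q_+$ over a block is $\lesssim\lambda\Omega\ell^d$, by~\eqref{eq:q}, Step 2, \eqref{eq:N} and~\eqref{eq:scales}. Finally, Lemma~\ref{lem:expansion} and~\eqref{eq:comm} give
\[
W_\le(v)-W_\le(m)+\frac\alpha2m^2|\Lambda|=Q_0(v)-R(v)\le Q_+(v)-Q_-(v)-c'\big(R(v)+Q_1(v)\big).
\]
This proves Proposition~\ref{prop:coercive}, and completes the proof of Theorem~\ref{th:main}. \qed

\end{document}
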